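\documentclass[12pt]{amsart}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amsmath,amssymb,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{question}{Question}[section]
\newtheorem{remark}[question]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title[Riesz means for arbitrary convex bodies]{Endpoint Estimates for Riesz Means Associated with Arbitrary Convex Bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Riesz means, convex body, weak type $(1,1)$ bound, critical index, almost everywhere convergence}
\subjclass[2020]{Primary 42B15, 42B25; Secondary 52A20}

\begin{abstract}
Let $\rho$ be the Minkowski functional of a convex body in $\R^d$, $d\ge3$. We study the multipliers $(1-\rho)_+^\lambda$ on $L^1$ without any smoothness or curvature hypothesis. For every convex body in $\R^3$, we prove that the Riesz means of the critical order $\lambda=1$ are of weak type $(1,1)$. For $\lambda>1$ we prove that the means of every integrable function converge in norm and almost everywhere. Thus the theorems of Bochner and Christ for the ball hold for all three-dimensional convex bodies. In each dimension $d\ge4$, on the other hand, we construct a symmetric convex body for which no Riesz mean, however large its order, is of weak type $(1,1)$ or bounded on $L^p$ with $p<12/11$.
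\end{abstract}

\maketitle

\section{Introduction}\label{S1}

The summation of multiple Fourier integrals is one of the oldest topics of harmonic analysis, and its results depend on the shape of the region over which one sums. Let $\Omega\subset\R^d$ be a \emph{convex body}, by which we mean a compact convex set with the origin in its interior. Let $\rho(\xi)=\inf\{t>0:\xi\in t\Omega\}$. The Riesz means of order $\lambda>0$ are defined by
$$\widehat{S^\lambda_tf}(\xi)=\Big(1-\frac{\rho(\xi)}{t}\Big)_+^{\lambda}\widehat f(\xi),\qquad t>0.$$
We write $S^\lambda=S^\lambda_1$ and denote the convolution kernel of $S^\lambda$ by $K^\lambda$.

The case of the ball goes back to Bochner \cite{Bo}. Here $K^\lambda$ is integrable exactly when $\lambda$ exceeds the critical index $(d-1)/2$, and then $S^\lambda_tf\to f$ in norm and almost everywhere for $f\in L^1$. The critical index itself was treated by Christ.

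\begin{thmA}[\cite{Ch}]
If $\Omega$ is the unit ball of $\R^d$, $d\geq 2$, then $S^{(d-1)/2}$ is of weak type $(1,1)$.
\end{thmA}

Christ and Sogge \cite{CS} and Tao \cite{Tao} proved such endpoint bounds for expansions attached to elliptic operators with smooth symbols. For bodies with nonsmooth boundary there is a good theory in the plane. It began with the $L^1$ estimates of Podkorytov \cite{Po}, and Seeger and Ziesler showed that no convex domain has a larger critical index than the disc.

\begin{thmB}[\cite{SZ}]
Let $\Omega\subset\R^2$ be any convex body and let $1\le p\le\infty$. Then $S^\lambda$ is bounded on $L^p(\R^2)$ if $\lambda>\max\{0,\,2|\frac1p-\frac12|-\frac12\}$.
\end{thmB}

See Cladek \cite{Cl} for further planar results. In higher dimensions, Brandolini, Hofmann and Iosevich \cite{BHI} proved that the spherical $L^2$ averages of $\widehat{\one_\Omega}$ decay, for every convex body, at least as fast as for the ball. One may therefore hope that the $L^1$ theory of the ball carries over as well.

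There is, however, an obstacle which does not come from the boundary of $\Omega$. The second derivatives of $\rho$ are only measures, and they can be singular along cones which cross the whole support of the multiplier. Raising $\lambda$ does not remove these singularities. In general the multiplier has no more than $3/2$ derivatives in $L^2$, whereas Bernstein's criterion for an integrable kernel asks for more than $d/2$. To our knowledge, the following question has not been answered in any dimension $d\ge3$.

\begin{question}\label{que}
Let $\Omega$ be an arbitrary convex body in $\R^d$, $d\ge3$. Is $S^{(d-1)/2}$ of weak type $(1,1)$? Is $S^\lambda$ bounded on $L^1$ for $\lambda>(d-1)/2$, or at least for some $\lambda$?
\end{question}

We answer this question in every dimension. For $d=3$ we normalize the body so that, for some $L\ge1$,
\begin{equation}\label{norm}
B(0,1)\subset\Omega\subset \overline{B(0,L)}.
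\end{equation}
The critical means in $\R^3$ are the Fej\'er means $S^1_t$.

\begin{theorem}\label{thm1}
Let $\Omega\subset\R^3$ be a convex body satisfying \eqref{norm}. Then
$$\sup_{t>0}\|S^1_tf\|_{L^{1,\infty}(\R^3)}\le C_L\|f\|_{L^1(\R^3)}.$$
Moreover, $S^1_tf\to f$ in $L^{1,\infty}$ as $t\to\infty$ for every $f\in L^1(\R^3)$.
\end{theorem}

Above the critical index we obtain a pointwise bound for the kernel, which also controls the maximal operator.

\begin{theorem}\label{thm2}
Let $\Omega$ be as in Theorem \ref{thm1} and let $\lambda>1$. There are $c>0$ and $q>1$, depending only on $\lambda$, and a function $\omega$ with $\|\omega\|_{L^q(\Sp^2)}\le C_{L,\lambda}$, such that
\begin{equation}\label{ptw}
|K^\lambda(x)|\le\omega(x/|x|)\,(1+|x|)^{-3-c}.
\end{equation}
Consequently $S^\lambda$ is bounded on $L^p(\R^3)$ for $1\le p\le\infty$, and
$$\Big\|\sup_{t>0}|S^\lambda_tf|\Big\|_{L^{1,\infty}(\R^3)}\le C_{L,\lambda}\|f\|_{L^1(\R^3)}.$$
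If $f\in L^p(\R^3)$ and $1\le p<\infty$, then $S^\lambda_tf\to f$ in norm and almost everywhere.
\end{theorem}

\begin{remark}
The index $1$ cannot be lowered in either theorem. For the ball, $K^\lambda\notin L^{1,\infty}$ if $\lambda<1$, and $K^1\notin L^1$. The operator norms above are unchanged by linear transformations of $\Omega$, and by John's theorem one may take $L=\sqrt3$ when $\Omega=-\Omega$. Hence the bound in Theorem \ref{thm1} holds with an absolute constant for all norms on $\R^3$.
\end{remark}

From dimension four on, the answer to both parts of Question \ref{que} is negative.

\begin{theorem}\label{thm3}
For each $d\ge4$ there is a convex body $\Omega=-\Omega$ in $\R^d$ such that $S^\lambda$ is unbounded on $L^p(\R^d)$ for all $\lambda>0$ and all $1\le p<12/11$. In particular, $S^\lambda$ is not of weak type $(1,1)$ for any $\lambda>0$.
\end{theorem}

We do not claim that the exponent $12/11$ is optimal. The proofs rest on the following ideas.

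$\bullet$ In $\R^3$, Plancherel's theorem bounds the $L^1$ norm of each dyadic piece of the kernel by a constant, and this cannot be summed. The main new step is a power gain (Proposition \ref{key}). Where $\nabla\rho$ oscillates little, the $L^2$ bound improves. Where it oscillates much, a bound for the Monge--Amp\`ere mass forces the Hessian to be nearly of rank one, and the kernel concentrates on few directions. This is a quantitative relative of the theorem of Ewald, Larman and Rogers \cite{ELR} on the directions of segments in the boundary of a convex body, although we do not use that theorem.

$\bullet$ Given this gain, Theorem \ref{thm1} follows by estimating the bad part of a Calder\'on--Zygmund decomposition in $L^2$. This method is due to Fefferman \cite{Fe} and Christ \cite{Ch}, and we use it in the form given by Tao \cite{Tao}. For Theorem \ref{thm2} we also express the kernel through the areas of parallel sections and use Brunn's concavity theorem, a device familiar from \cite{GKS}.

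$\bullet$ The body in Theorem \ref{thm3} is a ball from which many small caps have been cut. In $\R^4$, a cap of radius $r$ contributes mass about $r^2$ to each distant dyadic piece of the kernel, and there is room for about $r^{-3}$ such caps.

Section \ref{S2} contains the kernel estimates. Theorems \ref{thm1}, \ref{thm2} and \ref{thm3} are proved in Sections \ref{S3}, \ref{S4} and \ref{S5}, respectively.

\medskip

{\bf Notation:} We write $X\lesssim Y$ if $X\le CY$, where $C$ may depend on $L$, $\lambda$ and fixed cutoff functions. We write $X\simeq Y$ if also $Y\lesssim X$. Our Fourier transform is $\widehat u(x)=\int u(\xi)e^{-ix\cdot\xi}d\xi$. For a function $F$ on $[0,\infty)$, the inverse Fourier transform of $F\circ\rho$ is denoted by $K_F$. The Hessian of $h$ is $D^2h$. If $h$ is convex, its entries are bounded in modulus by $\Delta h$.

\section{Preliminary}\label{S2}

\subsection{Reductions}\label{red}

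In Sections \ref{S2}--\ref{S4} the body $\Omega\subset\R^3$ satisfies \eqref{norm}. Thus $|\xi|/L\le\rho(\xi)\le|\xi|$, and $\rho$ has Lipschitz constant at most $1$.

When proving kernel estimates we may assume that $\rho$ is smooth away from the origin. Indeed, average $\rho(O\xi)$ over $O\in SO(3)$ against a smooth approximate identity. The resulting functions are convex, homogeneous, smooth away from the origin, and obey the same bounds. They converge to $\rho$ locally uniformly, so the corresponding kernels converge uniformly. Our estimates then pass to the limit by Fatou's lemma.

Fix $\vartheta\in C_c^\infty((1/2,2))$ with $\vartheta\ge0$ and $\sum_{l\in\mathbb Z}\vartheta(2^lu)=1$ for $u>0$. We decompose
\begin{equation}\label{dec}
(1-t)_+^\lambda=F_*(t)+\sum_{l\ge2}2^{-l\lambda}F_l(t),\qquad F_l(t)=\big(2^l(1-t)\big)_+^\lambda\,\vartheta\big(2^l(1-t)\big).
\end{equation}
The function $F_*$ is smooth on $[0,\infty)$ and supported in $[0,1]$. The function $F_l$ is supported in $[1-2^{1-l},1]$, and $|F_l^{(k)}|\le C_k2^{kl}$.

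\subsection{Two $L^2$ estimates}

The following inequalities are standard.

\begin{lemma}\label{L2}
Let $u\in L^1(\R^n)$ and $R>0$. Then
\begin{equation}\label{energy}
\int_{|x|\le R}|\widehat u|^2\lesssim R^n\|u\|_1\sup_\eta\int_{B(\eta,1/R)}|u|.
\end{equation}
If $u$ is bounded and has finite total variation $\|\nabla u\|_1$, then
\begin{equation}\label{BV}
\int_{R\le|x|\le2R}|\widehat u|^2\lesssim R^{-1}\|u\|_\infty\|\nabla u\|_1.
\end{equation}
\end{lemma}

\begin{proof}
Let $v(\eta)$ be the average of $u$ over $B(\eta,1/R)$. Then $|\widehat u(x)|\le2|\widehat v(x)|$ for $|x|\le R$, and $\|v\|_2^2\le\|v\|_1\|v\|_\infty$. This gives \eqref{energy}. Next, $\sum_k|e^{ix_k/R}-1|^2\gtrsim1$ for $R\le|x|\le2R$. So the left side of \eqref{BV} is at most $C\sum_k\|u(\cdot+e_k/R)-u\|_2^2$, and each of these terms is at most $2R^{-1}\|u\|_\infty\|\nabla u\|_1$.
\end{proof}

Clearly \eqref{energy} remains true if the integral is taken over $|x|\le CR$ with $C$ fixed.

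\subsection{Convex functions of two variables}

Let $h$ be smooth and convex on $B(0,2)\subset\R^2$, with $|\nabla h|\le1$. For $0<r\le1/40$, tile the plane by squares $P$ of side $r$, and let $\mathcal P$ consist of those whose centers $\eta_P$ lie in $B(0,1+r)$. For $P\in\mathcal P$ set
$$M_P=\int_{B(\eta_P,6r)}D^2h,$$
and let $\mu_P\ge\nu_P\ge0$ be the eigenvalues of this matrix.

\begin{lemma}\label{cvx}
\begin{enumerate}[{\rm(i)}]
\item For every disc $B(\eta,\delta)\subset B(0,2)$ we have $\int_{B(\eta,\delta)}\Delta h\le2\pi\delta$. In particular, $\mu_P\lesssim r$ and $\sum_P\mu_P\lesssim1$.
\item If $B(\eta,\delta)\subset B(\eta_P,3r)$, then $\int_{B(\eta,\delta)}\Delta h\lesssim\delta\mu_P/r$.
\item We have $\sum_P\mu_P\nu_P\lesssim r^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows from the divergence theorem and the bounded overlap of the discs $B(\eta_P,6r)$.

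For (ii), two applications of the Poincar\'e inequality give an affine function $\ell$ with $\int_{B(\eta_P,6r)}|h-\ell|\lesssim r^2\mu_P$. A convex function $g$ of two variables satisfies
$$\sup_{B(\eta,t)}|\nabla g|\lesssim t^{-3}\int_{B(\eta,2t)}|g|;$$
see \cite[Section 6.3]{EG}. Hence $|\nabla(h-\ell)|\lesssim\mu_P/r$ on $B(\eta_P,3r)$. Now apply the divergence theorem to $h-\ell$.

For (iii), let $h_r$ be the convolution of $h$ with a smooth probability density which is supported in $B(0,8r)$ and is at least $cr^{-2}$ on $B(0,7r)$. On $B(0,3/2)$ the function $h_r$ is convex and $|\nabla h_r|\le1$. On $P$ we have $D^2h_r\ge cr^{-2}M_P$, and therefore $\det D^2h_r\ge c^2r^{-4}\mu_P\nu_P$. The gradient of a convex function is injective on the set where its Hessian is invertible. Thus
$$r^{-2}\sum_P\mu_P\nu_P\lesssim\int_{B(0,3/2)}\det D^2h_r\le|B(0,1)|.\qedhere$$
\end{proof}

\subsection{A key estimate for conical multipliers}

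We write $\xi=(\xi',\xi_3)\in\R^2\times\R$. Fix $\psi\in C_c^\infty(B(0,1))$ on $\R^2$ and a compact interval $I\subset(0,\infty)$.

\begin{proposition}\label{key}
Let $h$ be smooth and convex on $B(0,2)\subset\R^2$, with $|h|\le1$ and $|\nabla h|\le1$. Let $\varphi$ be a smooth function supported in $I$ with $\|\varphi\|_{C^4}\le1$. Then $a(\xi)=\varphi(\xi_3)(\psi h)(\xi'/\xi_3)$ satisfies
$$\int_{|x|\ge R}|\widehat a(x)|\,dx\lesssim(1+R)^{-1/60},\qquad R\ge0.$$
\end{proposition}

\begin{proof}
Put $g=\psi h$ and $x=(y,z)\in\R^2\times\R$. The substitution $\xi=\tau(\eta,1)$ gives
$$\widehat a(y,z)=\int\tau^2\varphi(\tau)\widehat g(\tau y)e^{-i\tau z}d\tau=\int g(\eta)\,\widehat{\tau^2\varphi}(z+y\cdot\eta)\,d\eta.$$
Hence $|\widehat a(y,z)|\lesssim(1+(|z|-|y|)_+)^{-4}$. So the region $|y|\le C$ contributes $O(1)$ to the integral of $|\widehat a|$, and for $R\geq 1$ the region $|y|\le R$, $|z|\ge2R$ contributes $O(R^{-1})$.

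For $u\in L^1(\R^2)$ and $E\subset\R^2$ define
$$\mathcal Ku(y,z)=\int\varphi(\tau)\widehat u(\tau y)e^{-i\tau z}d\tau=\int u(\eta)\widehat\varphi(z+y\cdot\eta)\,d\eta,$$
$$\mathcal I(u,E)=\int_E\int_\R|\mathcal Ku(y,z)|\,dz\,dy.$$
Then $\widehat a=-|y|^{-2}\mathcal K(\Delta g)$. By dyadic summation it suffices to show, for large $R$, that
\begin{equation}\label{goal}
\mathcal I(\Delta g,\Gamma)\lesssim R^{2-1/60},\qquad\Gamma=\{y:R\le|y|\le2R\}.
\end{equation}
We use the parameters
$$r=R^{-1/2},\qquad\alpha=r^{1/5},\qquad\kappa=r^{1/15}.$$

\emph{Step 1: localization in $z$.} Suppose that $u$ is supported in $B(\eta_0,s)$ with $r\le s\le1$. Let $E\subset\Gamma$ and $E^*=\bigcup_{\tau\in I}\tau E$. We claim that
\begin{equation}\label{loc}
\mathcal I(u,E)\lesssim(sR|E|)^{1/2}\|\widehat u\|_{L^2(E^*)}+R^{3/2}\|u\|_1.
\end{equation}
Fix $y\in E$. By the second formula for $\mathcal Ku$, the integral over $|z+y\cdot\eta_0|\ge4sR$ is at most $C(sR)^{-1}\|u\|_1\le CR^{-1/2}\|u\|_1$. By the Cauchy--Schwarz inequality and Plancherel's theorem, the integral over the remaining $z$ is at most $C(sR)^{1/2}(\int_I|\widehat u(\tau y)|^2d\tau)^{1/2}$. Integration in $y$ and another use of the Cauchy--Schwarz inequality give \eqref{loc}.

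\emph{Step 2: decomposition.} We have $\Delta g=\psi\Delta h+b$, where $b$ is bounded and supported in $B(0,1)$. By \eqref{loc} with $s=1$,
\begin{equation}\label{e0}
\mathcal I(b,\Gamma)\lesssim R^{3/2}.
\end{equation}
Take a nonnegative partition of unity $\{\chi_P\}_{P\in\mathcal P}$ on $B(0,1)$, where $\chi_P$ is supported in $B(\eta_P,r)$ and has derivatives of order $k$ of size $O(r^{-k})$. Put
$$\zeta_P=\chi_P\psi,\qquad u_P=\zeta_P\Delta h.$$
Let $\mathcal P_1=\{P\in\mathcal P:\mu_P>\kappa r\}$. By parts (i) and (iii) of Lemma \ref{cvx},
\begin{equation}\label{count}
\#\mathcal P_1\lesssim\frac1{\kappa r},\qquad\sum_{P\in\mathcal P_1}\nu_P\lesssim\frac r\kappa .
\end{equation}

\emph{Step 3: the squares outside $\mathcal P_1$.} Let $u=\sum_{P\notin\mathcal P_1}u_P$, so that $\|u\|_1\lesssim1$. A disc of radius $1/R$ which meets the support of $u$ lies in $B(\eta_P,3r)$ for some $P\notin\mathcal P_1$. By Lemma \ref{cvx}(ii), the integral of $|u|$ over this disc is $O(\kappa/R)$. Hence \eqref{energy} gives $\|\widehat u\|_{L^2(\Gamma^*)}^2\lesssim\kappa R$, and \eqref{loc} yields
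\begin{equation}\label{e1}
\mathcal I(u,\Gamma)\lesssim\kappa^{1/2}R^2+R^{3/2}.
\end{equation}

\emph{Step 4: the squares in $\mathcal P_1$.} Fix $P\in\mathcal P_1$. By \eqref{energy} and Lemma \ref{cvx}(i), any function $U$ with $|U|\lesssim\one_{B(\eta_P,r)}\Delta h$ satisfies
\begin{equation}\label{U}
\|\widehat U\|_{L^2(\Gamma^*)}\lesssim(R\|U\|_1)^{1/2}\lesssim(rR)^{1/2}.
\end{equation}
Let $v$ be a unit eigenvector of $M_P$ for the eigenvalue $\nu_P$. Split $\Gamma$ into
$$E_1=\{y\in\Gamma:|y\cdot v|\le\alpha|y|\}\qquad\text{and}\qquad E_2=\Gamma\setminus E_1.$$
Since $|E_1|\lesssim\alpha R^2$, we get from \eqref{loc} with $s=r$ and from \eqref{U} that
\begin{equation}\label{e2}
\mathcal I(u_P,E_1)\lesssim\alpha^{1/2}rR^2+R^{3/2}\|u_P\|_1.
\end{equation}

On $E_2$ we use that $w=\partial_v^2h$ has small mass. We have $0\le w\le\Delta h$ and $\|\zeta_Pw\|_1\lesssim\nu_P$. Since $\partial_v^2\Delta h=\Delta w$, the product rule gives
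$$\partial_v^2u_P=\Delta(\zeta_Pw)+2\partial_v\big((\partial_v\zeta_P)\Delta h\big)-2\operatorname{div}(w\nabla\zeta_P)-(\partial_v^2\zeta_P)\Delta h+w\Delta\zeta_P.$$
Take Fourier transforms and apply \eqref{U} to each term on the right. On $E_2^*$ we have $|y\cdot v|\gtrsim\alpha R$, so
$$\alpha^2R^2\|\widehat{u_P}\|_{L^2(E_2^*)}\lesssim R^2(R\nu_P)^{1/2}+(Rr^{-1}+r^{-2})(rR)^{1/2}.$$
Because $Rr^{-1}+r^{-2}\le2rR^2$, it follows from \eqref{loc} that
\begin{equation}\label{e3}
\mathcal I(u_P,E_2)\lesssim\alpha^{-2}R^2\big((r\nu_P)^{1/2}+r^2\big)+R^{3/2}\|u_P\|_1.
\end{equation}

\emph{Step 5: summation.} By \eqref{count} and the Cauchy--Schwarz inequality,
$$\sum_{P\in\mathcal P_1}\big((r\nu_P)^{1/2}+r^2\big)\lesssim\kappa^{-1}r^{1/2}.$$
Also $\sum_P\|u_P\|_1\lesssim1$. Combining \eqref{e0}, \eqref{e1}, \eqref{e2} and \eqref{e3}, we obtain
$$R^{-2}\mathcal I(\Delta g,\Gamma)\lesssim R^{-1/2}+\kappa^{1/2}+\kappa^{-1}\alpha^{1/2}+\kappa^{-1}\alpha^{-2}r^{1/2}\lesssim r^{1/30}.$$
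This is \eqref{goal}.
\end{proof}

\subsection{Kernels of functions of $\rho$}

\begin{lemma}\label{smooth}
If $F$ is smooth on $[0,\infty)$ and supported in $[0,1]$, then
$$\int_{\R^3}|K_F(x)|(1+|x|)^{1/100}dx\lesssim\|F\|_{C^8}.$$
\end{lemma}

\begin{proof}
Write $\|m\|_*=\int|\widehat m(x)|(1+|x|)^{1/100}dx$. We first show that
\begin{equation}\label{G}
\|G\circ\rho\|_*\lesssim\|G\|_{C^8}
\end{equation}
for smooth $G$ supported in $[1/4,4L]$. By a partition of unity on the sphere and a rotation, it suffices to treat $\varphi_0(\xi_3)\psi(\xi'/\xi_3)G(\rho(\xi))$, where $\varphi_0\in C_c^\infty((0,\infty))$ and $\psi\in C_c^\infty(B(0,1))$ are fixed.

Fourier inversion for $G\circ\exp$ gives $G(t)=\int G^\sharp(\sigma)t^{i\sigma}d\sigma$, with $|G^\sharp(\sigma)|\lesssim\|G\|_{C^8}(1+|\sigma|)^{-8}$. Put $h(\eta)=\rho(\eta,1)$. The function under consideration equals
\begin{equation}\label{mellin}
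\int G^\sharp(\sigma)\,\varphi_0(\xi_3)\xi_3^{i\sigma}\,(\psi h^{i\sigma})(\xi'/\xi_3)\,d\sigma.
\end{equation}
On $B(0,2)$ the function $h$ is convex, $|\nabla h|\le1$ and $1/L\le h\le3$. Let $\Phi(t)$ be the real or imaginary part of $t^{i\sigma}$. On $[1/L,3]$ we have $|\Phi|+|\Phi'|+|\Phi''|\le\Lambda$, where $\Lambda=C(1+|\sigma|)^2$. Set $h_2=\Lambda(h+|\eta|^2)$ and $h_1=\Phi(h)+h_2$. Then
$$D^2h_1=(\Phi'(h)+\Lambda)D^2h+\Phi''(h)\nabla h\otimes\nabla h+2\Lambda\,\mathrm{Id}\ge0.$$
Thus $\Phi(h)=h_1-h_2$ is a difference of convex functions whose values and gradients are $O(\Lambda)$. The $C^4$ norm of $\varphi_0(\tau)\tau^{i\sigma}$ is $O((1+|\sigma|)^4)$. By Proposition \ref{key}, the norm $\|\cdot\|_*$ of the integrand in \eqref{mellin} is at most $C|G^\sharp(\sigma)|(1+|\sigma|)^6$. This proves \eqref{G}.

Now choose $\beta\in C_c^\infty(B(0,2L))$ equal to $1$ on $B(0,L)$, and let $\gamma(\xi)=\beta(\xi)-\beta(2\xi)$. Choose $\chi\in C_c^\infty((1/4,4L))$ equal to $1$ on $[1/2,2L]$, and let $G_k(t)=(F(2^{-k}t)-F(0))\chi(t)$. Then $\|G_k\|_{C^8}\lesssim2^{-k}\|F\|_{C^8}$ and
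$$F(\rho(\xi))=F(0)\beta(\xi)+\sum_{k\ge0}\gamma(2^k\xi)\,G_k(\rho(2^k\xi)).$$
We have $\|m_1m_2\|_*\lesssim\|m_1\|_*\|m_2\|_*$ and $\|m(2^k\cdot)\|_*\le2^{k/100}\|m\|_*$. The lemma therefore follows from \eqref{G}.
\end{proof}

For the functions $F_l$ in \eqref{dec}, Lemma \ref{smooth} loses a large power of $2^l$. We recover the correct power by combining it with an $L^2$ estimate.

\begin{proposition}\label{sharp}
With $\varepsilon=1/4000$, we have for all $l\ge2$
$$\int_{\R^3}|K_{F_l}(x)|(1+2^{-l}|x|)^{\varepsilon}dx\lesssim2^l.$$
\end{proposition}

\begin{proof}
The function $m=F_l\circ\rho$ is supported in the shell $\Sigma=\{1-2^{1-l}\le\rho\le1\}$, and $|\Sigma|\lesssim2^{-l}$. By Plancherel's theorem, $\int_{|x|\le2^l}|K_{F_l}|\lesssim2^{3l/2}2^{-l/2}=2^l$.

Let $R=2^j$ with $j\ge l$. The divergence theorem gives $\int_{B(\xi,\delta)}\Delta\rho\lesssim\delta^2$ for every ball. By homogeneity, $\int_{t\Omega}\Delta\rho=t^2\int_\Omega\Delta\rho$, and so $\int_\Sigma\Delta\rho\lesssim2^{-l}$. Write
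$$\Delta m=F_l''(\rho)|\nabla\rho|^2+F_l'(\rho)\Delta\rho=u_1+u_2.$$
The preceding facts show that
$$\|u_1\|_\infty+\|\nabla u_1\|_1\lesssim2^{2l},\qquad\|u_2\|_1\lesssim1,\qquad\sup_\xi\int_{B(\xi,1/R)}|u_2|\lesssim2^lR^{-2}.$$
Apply \eqref{BV} to $u_1$ and \eqref{energy} to $u_2$. The Cauchy--Schwarz inequality then gives
$$J_j:=\int_{R\le|x|\le2R}|K_{F_l}|\lesssim R^{-2}R^{3/2}\big(2^{2l}R^{-1/2}+2^{l/2}R^{1/2}\big)=2^l\big(2^{l-j}+2^{-l/2}\big).$$
On the other hand, Lemma \ref{smooth} gives $J_j\lesssim2^{8l-j/100}$. We use the first bound if $j\le1000l$ and the second if $j>1000l$. In both cases $J_j\lesssim2^l2^{-(j-l)/2000}$. Summation in $j$ completes the proof.
\end{proof}

\section{Proof of Theorem \ref{thm1}}\label{S3}

Let $\lambda=1$ and $m=(1-\rho)_+$. By dilation it suffices to consider $t=1$. Fix $f\in L^1$ and $\alpha>0$. Let $\{Q\}$ be the maximal dyadic cubes on which the average of $|f|$ exceeds $\alpha$, and let $\ell(Q)$ denote side length. Then $\int_Q|f|\le8\alpha|Q|$, and the set $E=\bigcup3Q$ has measure at most $27\|f\|_1/\alpha$. Write
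$$f=g+\sum_{k\ge0}B_k,\qquad B_0=\sum_{\ell(Q)\le1}f\one_Q,\qquad B_k=\sum_{\ell(Q)=2^k}f\one_Q\quad(k\ge1).$$
We have $|g|\le\alpha$ almost everywhere, so $\|S^1g\|_2^2\le\alpha\|f\|_1$. Moreover,
\begin{equation}\label{dens}
\sup_x\int_{B(x,2^k)}|B_k|\lesssim\alpha2^{3k},\qquad k\ge0.
\end{equation}

We split the multiplier as $m=m_k+n_k$, where $m_0=0$ and
$$m_k=F_*\circ\rho+\sum_{2\le l\le k}2^{-l}F_l\circ\rho,\qquad k\ge1.$$
Lemma \ref{smooth} and Proposition \ref{sharp} give
$$\int_{|x|\ge2^k}|\widehat{m_k}|\lesssim1+\sum_{l\le k}2^{-\varepsilon(k-l)}\lesssim1.$$
A point outside $3Q$ has distance at least $\ell(Q)$ from $Q$. Therefore
\begin{equation}\label{L1part}
\sum_{k\ge0}\|m_k(D)B_k\|_{L^1(\R^3\setminus E)}\lesssim\|f\|_1.
\end{equation}

It remains to prove that
\begin{equation}\label{L2part}
\Big\|\sum_{k\ge0}n_k\widehat{B_k}\Big\|_2^2\lesssim\alpha\|f\|_1.
\end{equation}
Let $\Sigma_k=\{1-2^{-k}\le\rho\le1\}$. Then $0\le n_k\le(1-\rho)\one_{\Sigma_k}$, and hence $\sum_k4^kn_k^2\le2$. By the Cauchy--Schwarz inequality, the left side of \eqref{L2part} is at most
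\begin{equation}\label{CS}
2\sum_{k\ge0}4^{-k}\int_{\Sigma_k}|\widehat{B_k}|^2.
\end{equation}
Fix a nonnegative Schwartz function $w$ such that $w\ge1$ on $B(0,1)$ and $\widehat w$ is supported in $B(0,1)$. Let $\Sigma_k'$ be the $2^{-k}$-neighborhood of $\Sigma_k$. Since $\rho$ is Lipschitz, $|\Sigma_k'|\lesssim2^{-k}$. The function $w_k=\one_{\Sigma_k'}*2^{3k}w(2^k\cdot)$ satisfies $w_k\gtrsim\one_{\Sigma_k}$. Its Fourier transform is supported in $B(0,2^k)$ and bounded by $C2^{-k}$. By \eqref{dens},
$$\int_{\Sigma_k}|\widehat{B_k}|^2\lesssim\int w_k|\widehat{B_k}|^2\lesssim2^{-k}\iint_{|x-y|\le2^k}|B_k(x)||B_k(y)|\,dx\,dy\lesssim4^k\alpha\|B_k\|_1.$$
Inserting this into \eqref{CS} proves \eqref{L2part}. The weak type inequality now follows from the bounds for $|E|$ and $S^1g$, from \eqref{L1part} and \eqref{L2part}, and from Chebyshev's inequality.

Finally, suppose that $\widehat f\in C_c^\infty$. For large $t$ we have $S^1_tf-f=-t^{-1}\rho(D)f$, and $\rho(D)f\in L^1$ by Lemma \ref{smooth} and a dilation. So $S^1_tf\to f$ in $L^1$. Such functions are dense in $L^1$, and the uniform weak type bound gives convergence in $L^{1,\infty}$ for all $f\in L^1$. \qed

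\section{Proof of Theorem \ref{thm2}}\label{S4}

For $j\ge0$ and $\theta\in\Sp^2$ put
$$\omega_j[F](\theta)=2^{3j}\sup_{2^j\le r\le2^{j+1}}|K_F(r\theta)|.$$
We prove two bounds for the integral of this function. As explained in Section \ref{red}, we may assume in doing so that $\rho$ is smooth away from the origin.

Euler's identity gives $x\cdot\nabla K_F=-3K_F-K_{tF'(t)}$. By the fundamental theorem of calculus in $r$ and Lemma \ref{smooth}, every smooth $F$ supported in $[0,1]$ satisfies
\begin{equation}\label{supa}
\|\omega_j[F]\|_{L^1(\Sp^2)}\lesssim\int_{|x|\ge2^j}\big(|K_F|+|K_{tF'(t)}|\big)\lesssim2^{-j/100}\|F\|_{C^9}.
\end{equation}
The second bound has no decay in $j$, but it has the right dependence on $l$.

\begin{lemma}\label{sup}
For $l\ge2$ and $j\ge0$ we have $\|\omega_j[F_l]\|_{L^1(\Sp^2)}\lesssim(1+j)2^l$.
\end{lemma}

\begin{proof}
Let $R=2^j$ and $R\le r\le2R$. Let $A_\theta(s)$ be the area of the section $\{\xi\in\Omega:\xi\cdot\theta=s\}$, and let $p_\theta=\max_{\xi\in\Omega}\xi\cdot\theta\in[1,L]$. The function $A_\theta$ is smooth in the interior of its support. By Brunn's theorem, $\sqrt{A_\theta}$ is concave on this support, which contains $[-1,p_\theta]$. In particular
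\begin{equation}\label{brunn}
A_\theta''\le2\big((\sqrt{A_\theta})'\big)^2\qquad\text{on }(-1,p_\theta).
\end{equation}
Since $F_l\circ\rho=-\int F_l'(t)\one_{t\Omega}\,dt$, we have
\begin{equation}\label{sect}
(2\pi)^3K_{F_l}(r\theta)=\int A_\theta(s)\Psi''(rs)\,ds,\qquad\Psi(\sigma)=\int F_l'(t)\,t\,e^{it\sigma}dt.
\end{equation}
Integration by parts shows that $|\Psi(\sigma)|+|\Psi''(\sigma)|\lesssim(1+2^{-l}|\sigma|)^{-2}$. Fix $\chi\in C_c^\infty((-3/4,3/4))$ with $0\le\chi\le1$ and $\chi=1$ on $[-1/2,1/2]$. We treat $\chi A_\theta$ and $(1-\chi)A_\theta$ separately.

\emph{Central sections.} By concavity, $\sqrt{A_\theta}$ has derivative $O(1)$ on $[-3/4,3/4]$. By \eqref{brunn}, on this interval $A_\theta''\le C$ and $|(\chi A_\theta)''|\lesssim 1+2C-A_\theta''$. For fixed $\xi\ne0$, the image of surface measure under $\theta\mapsto\xi\cdot\theta$ has density $2\pi/|\xi|$ on $[-|\xi|,|\xi|]$. Hence, for $|s|<1$,
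$$\int_{\Sp^2}A_\theta(s)\,d\theta=2\pi\int_{\Omega\setminus B(0,|s|)}\frac{d\xi}{|\xi|}=2\pi\int_\Omega\frac{d\xi}{|\xi|}-4\pi^2s^2.$$
It follows that $\int_{\Sp^2}|(\chi A_\theta)''(s)|\,d\theta\lesssim1$ for all $s$. After two integrations by parts we get
\begin{equation}\label{mid}
\int_{\Sp^2}\sup_{R\le r\le2R}\Big|\int\chi A_\theta\,\Psi''(rs)\,ds\Big|d\theta\lesssim R^{-2}\int\frac{ds}{(1+2^{-l}R|s|)^2}\lesssim2^lR^{-3}.
\end{equation}

\emph{Outer sections.} Since $A_\theta(-s)=A_{-\theta}(s)$, it is enough to consider $s\ge1/2$. There $|\Psi(rs)|+|\Psi''(rs)|\lesssim2^l/R$. Put
$$a_t(\theta)=\sup\{A_\theta(s):s\ge p_\theta-4t\}.$$
On $[1/2,p_\theta]$ write $1-\chi=\sum_t\chi_t$, where $t$ runs over the dyadic numbers in $[1/R,2L]$ and $0\le\chi_t\le1$. For $t>1/R$ we take $\chi_t(s)=(1-\chi(s))\one_{s>0}\,\vartheta((p_\theta-s)/t)$. The remaining function $\chi_{1/R}$ is supported where $p_\theta-s\le2/R$.

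Let $t>1/R$. The support of $\chi_t$ has distance at least $ct$ from both ends of the interval $[\max\{-1,p_\theta-4t\},p_\theta]$. On this interval $\sqrt{A_\theta}$ is concave and at most $\sqrt{a_t}$. So $|(\sqrt{A_\theta})'|\lesssim\sqrt{a_t}/t$ on the support of $\chi_t$, and \eqref{brunn} gives $(\chi_tA_\theta)''\le Ca_t/t^2$. The function $(\chi_tA_\theta)''$ has integral zero and is supported in an interval of length $2t$. Therefore $\|(\chi_tA_\theta)''\|_1\lesssim a_t/t$, and
\begin{equation}\label{end}
\Big|\int\chi_tA_\theta\,\Psi''(rs)\,ds\Big|\lesssim2^lR^{-3}\,\frac{a_t(\theta)}t.
\end{equation}
For $t=1/R$ the same bound follows directly, without integration by parts.

We claim that
\begin{equation}\label{caps}
\int_{\Sp^2}a_t(\theta)^2\,d\theta\lesssim t^2.
\end{equation}
This is trivial for $t\ge1/8$. Let $t<1/8$ and $p_\theta-8t<s<p_\theta-4t$. Then $s>0$, and concavity on $[-1,p_\theta]$ gives $a_t(\theta)\le(1+L)^2A_\theta(s)$. Also $A_\theta(s+8t)=A_\theta(s+16t)=0$. Thus
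$$t\,a_t(\theta)^2\lesssim\int|A_\theta(s)-2A_\theta(s+8t)+A_\theta(s+16t)|^2ds.$$
We have $\widehat{A_\theta}(\tau)=\widehat{\one_\Omega}(\tau\theta)$. By Plancherel's theorem, the integral in $\theta$ of the right side is at most a constant times
$$\int_{\R^3}|\widehat{\one_\Omega}(x)|^2\min\{1,t|x|\}^4\,\frac{dx}{|x|^2}.$$
This is $O(t^3)$ by \eqref{BV}, because $\Omega$ has surface area at most $4\pi L^2$. So \eqref{caps} holds.

There are $O(1+j)$ values of $t$. The lemma follows from \eqref{sect}--\eqref{caps}.
\end{proof}

Now let $\lambda>1$ and $\omega_j=\omega_j[(1-t)_+^\lambda]$. By \eqref{dec}, \eqref{supa} and Lemma \ref{sup},
$$\|\omega_j\|_1\lesssim2^{-j/100}+\sum_{2\le l\le j/1000}2^{-l\lambda}2^{9l-j/100}+(1+j)\sum_{l>j/1000}2^{-l(\lambda-1)}\lesssim2^{-3cj}$$
for some $c=c(\lambda)>0$. Since $K^\lambda$ is bounded, we also have $\|\omega_j\|_\infty\lesssim2^{3j}$. Hence $\|\omega_j\|_q\lesssim2^{-2cj}$ if $q>1$ is close enough to $1$. The function
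$$\omega=C\Big(1+\sum_{j\ge0}2^{cj}\omega_j\Big)$$
then belongs to $L^q(\Sp^2)$ and satisfies \eqref{ptw}.

By \eqref{ptw} the kernel $K^\lambda$ is integrable, and its integral is $1$. This gives the $L^p$ bounds, convergence in norm, and uniform convergence for continuous functions of compact support. Splitting the right side of \eqref{ptw} into dyadic shells, we also obtain
$$\sup_{t>0}|S_t^\lambda f(x)|\lesssim M_\omega f(x):=\sup_{r>0}\frac1{r^3}\int_{|y|<r}\omega(y/|y|)|f(x-y)|\,dy.$$
Christ and Rubio de Francia \cite{CR} proved that $M_\omega$ is of weak type $(1,1)$ for $\omega\in L\log L(\Sp^2)$. In particular its weak type norm is at most $C_q\|\omega\|_q$. This proves the maximal inequality. Its $L^p$ version follows by interpolation with $L^\infty$, and almost everywhere convergence follows by density. \qed

\section{Proof of Theorem \ref{thm3}}\label{S5}

We first work in $\R^4$. For a symmetric convex body $\Omega$ put
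$$P_\Omega(x)=\int_{\R^4}e^{-\rho(\xi)}e^{ix\cdot\xi}d\xi.$$
Suppose that $S^\lambda$ is bounded on $L^p$. Applying it to a Schwartz function whose Fourier transform equals $1$ on $\Omega$, we see that $K^\lambda\in L^p$. The identity
$$e^{-\rho}=\frac1{\Gamma(\lambda+1)}\int_0^\infty(1-\rho/t)_+^\lambda\,t^\lambda e^{-t}dt$$
and Minkowski's inequality then give $P_\Omega\in L^p$. It is therefore enough to find $\Omega$ with $P_\Omega\notin L^p$ for all $1\le p<12/11$.

Since $e^{-\rho}=\int_0^\infty\one_{t\Omega}\,e^{-t}dt$ and $\Omega=-\Omega$, we have
\begin{equation}\label{P}
P_\Omega(x)=24\int_\Omega\Phi(x\cdot\xi)\,d\xi,\qquad\Phi(\sigma)=\operatorname{Re}\,(1+i\sigma)^{-5}.
\end{equation}
The function $\Phi$ is even, and $\Phi=\Theta'''$, where
$$\Theta(\sigma)=\frac1{24}\operatorname{Im}\,(1+i\sigma)^{-2}=-\frac{\sigma}{12(1+\sigma^2)^2}.$$
Let $\mathbb B$ be the closed unit ball. For $e\in\Sp^3$ and small $r>0$ define
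$$C(e,r)=\{\xi\in\mathbb B:\xi\cdot e>\cos r\},\qquad P_{e,r}(x)=\int_{C(e,r)}\Phi(x\cdot\xi)\,d\xi.$$

\begin{lemma}\label{cap}
Let $r$ be sufficiently small, $R=r^{-3}$ and $R\le\tau\le2R$. Let $\theta\in\Sp^3$ make an angle $\phi$ with $e$, and suppose that
\begin{equation}\label{band}
1\le\tau\cos(\phi-r)\le2.
\end{equation}
Then $|P_{e,r}(\tau\theta)|\ge c_0r^2R^{-3}$, where $c_0>0$ is absolute.
\end{lemma}

\begin{proof}
By \eqref{band}, $\phi=\pi/2+r+O(1/R)$. The hyperplane $\xi\cdot\theta=s$ meets $\mathbb B$ in a three-dimensional ball of radius $b(s)=\sqrt{1-s^2}$. Writing $s=\cos\beta$ with $0\le\beta\le\pi$, put
$$H(s)=b(s)-\frac{\cos r-s\cos\phi}{\sin\phi}=\frac{\cos(\beta-\phi)-\cos r}{\sin\phi}.$$
The hyperplane meets $C(e,r)$ exactly when $H(s)>0$, that is, when
$$s_-:=\cos(\phi+r)<s<\cos(\phi-r)=:s_+.$$
The section is then a cap of height $H(s)$, whose volume is $A=\pi H^2(b-H/3)$.

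On $[s_-,s_+]$ we have $|H|\lesssim r^2$, $|H'|\lesssim r$ and $|H''|+|H'''|\lesssim1$. At the endpoints, $H(s_\pm)=0$ and $|H'(s_\pm)|\simeq r$. Consequently
$$A(s_\pm)=A'(s_\pm)=0,\qquad A''(s_\pm)\simeq r^2,\qquad|A'''|\lesssim r.$$
Three integrations by parts in $P_{e,r}(\tau\theta)=\int_{s_-}^{s_+}A(s)\Theta'''(\tau s)\,ds$ give
$$\tau^3P_{e,r}(\tau\theta)=A''(s_+)\Theta(\tau s_+)-A''(s_-)\Theta(\tau s_-)-\int_{s_-}^{s_+}A'''(s)\Theta(\tau s)\,ds.$$
By \eqref{band}, the first term has modulus at least $cr^2$. Since $|s_-|\simeq r$, the second is $O(r^2(rR)^{-3})$. The third is $O(r/R)$. Both are $o(r^2)$ as $r\to0$.
\end{proof}

We now choose the caps. For all large $k$, take spherical discs $D_k\subset\Sp^3$ of radius comparable to $2^{-k}$, such that their doubles and the reflections of their doubles in the origin are pairwise disjoint. Put $r_k=2^{-k^2}$ and $R_k=r_k^{-3}$. Let $\mathcal E_k$ be a maximal $3r_k$-separated subset of $D_k$. Its cardinality is $N_k\simeq2^{-3k}R_k$. The caps $\pm C(e,r_k)$, for $e\in\mathcal E_k$ and all large $k$, are pairwise disjoint.

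Fix $k$ and $\tau\in[R_k,2R_k]$. For $e\in\mathcal E_k$, let $Z_e$ be the set of $\theta\in\Sp^3$ which satisfy \eqref{band} with $r=r_k$. This condition says that $\theta\cdot e$ lies in a certain interval of length comparable to $1/R_k$ inside $[-1/2,1/2]$. The projection of surface measure on $\Sp^3$ onto any two-dimensional subspace has constant density on the unit disc. Hence
$$|Z_e|\simeq R_k^{-1},\qquad|Z_e\cap Z_{e'}|\lesssim R_k^{-2}|e-e'|^{-1}\quad(e\ne e').$$
By separation, $\sum_{e'\ne e}|e-e'|^{-1}\lesssim2^{-2k}r_k^{-3}\simeq2^kN_k$. As in C\'ordoba's argument \cite{Co}, the Cauchy--Schwarz inequality gives
$$\Big|\bigcup_{e\in\mathcal E_k}Z_e\Big|\ge\frac{(\sum_e|Z_e|)^2}{\sum_{e,e'}|Z_e\cap Z_{e'}|}\gtrsim\frac{(N_k/R_k)^2}{N_k/R_k+2^k(N_k/R_k)^2}\gtrsim2^{-3k}.$$
Integrating in $\tau$ and using Lemma \ref{cap}, we find that the set
$$U_k=\Big\{x:R_k\le|x|\le2R_k,\ \max_{e\in\mathcal E_k}|P_{e,r_k}(x)|\ge c_0r_k^{11}\Big\}$$
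has measure $|U_k|\gtrsim2^{-3k}R_k^4=2^{-3k}r_k^{-12}$.

To prevent cancellation between the caps, we remove them at random. Let $\epsilon_e$, $e\in\bigcup_k\mathcal E_k$, be independent random variables taking the values $0$ and $1$ with equal probability. Define
$$\Omega=\{\xi\in\mathbb B:|\xi\cdot e|\le\cos r_k\text{ for all $k$ and all $e\in\mathcal E_k$ with }\epsilon_e=1\}.$$
This is a symmetric convex body containing $B(0,1/2)$. By \eqref{P} and the disjointness of the caps,
$$P_\Omega=P_{\mathbb B}-48\sum_k\sum_{e\in\mathcal E_k}\epsilon_eP_{e,r_k},$$
and the series converges absolutely.

Fix $x\in U_k$, and choose $e\in\mathcal E_k$ with $|P_{e,r_k}(x)|\ge c_0r_k^{11}$. Changing $\epsilon_e$ alone changes $P_\Omega(x)$ by at least $48c_0r_k^{11}$. So $|P_\Omega(x)|\ge c_0r_k^{11}$ with probability at least $1/2$. By Fubini's theorem, the event
\begin{equation}\label{event}
\big|\{x\in U_k:|P_\Omega(x)|\ge c_0r_k^{11}\}\big|\ge|U_k|/4
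\end{equation}
has probability at least $1/3$. Hence, with probability at least $1/3$, it occurs for infinitely many $k$. Fix such a body $\Omega$. For each $k$ satisfying \eqref{event},
$$\int_{\R^4}|P_\Omega|^p\gtrsim2^{-3k}r_k^{11p-12}=2^{(12-11p)k^2-3k}.$$
If $p<12/11$, the right side is unbounded. Thus $P_\Omega\notin L^p$, and $S^\lambda$ is unbounded on $L^p(\R^4)$ for every $\lambda>0$.

For $d>4$, take the body $\Omega\times[-1,1]^{d-4}$. Its Riesz multiplier restricts on $\R^4\times\{0\}$ to that of $\Omega$. By de Leeuw's theorem \cite{dL}, the restriction of a continuous $L^p$ multiplier to a linear subspace is an $L^p$ multiplier. So $S^\lambda$ is unbounded on $L^p(\R^d)$ for the same $p$ and $\lambda$.

Finally, $S^\lambda$ is bounded on $L^2$. If it were of weak type $(1,1)$, the Marcinkiewicz theorem would make it bounded on $L^p$ for all $1<p<2$, which we have just excluded. \qed

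\begin{thebibliography}{99}

\bibitem{Bo} S. Bochner, \emph{Summation of multiple Fourier series by spherical means}, Trans. Amer. Math. Soc. \textbf{40} (1936), 175--207.

\bibitem{BHI} L. Brandolini, S. Hofmann and A. Iosevich, \emph{Sharp rate of average decay of the Fourier transform of a bounded set}, Geom. Funct. Anal. \textbf{13} (2003), 671--680.

\bibitem{Ch} M. Christ, \emph{Weak type $(1,1)$ bounds for rough operators}, Ann. of Math. \textbf{128} (1988), 19--42.

\bibitem{CR} M. Christ and J. L. Rubio de Francia, \emph{Weak type $(1,1)$ bounds for rough operators, II}, Invent. Math. \textbf{93} (1988), 225--237.

\bibitem{CS} M. Christ and C. D. Sogge, \emph{The weak type $L^1$ convergence of eigenfunction expansions for pseudodifferential operators}, Invent. Math. \textbf{94} (1988), 421--453.

\bibitem{Cl} L. Cladek, \emph{Multiplier transformations associated to convex domains in $\R^2$}, J. Geom. Anal. \textbf{26} (2016), 3129--3175.

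\bibitem{Co} A. C\'ordoba, \emph{The Kakeya maximal function and the spherical summation multipliers}, Amer. J. Math. \textbf{99} (1977), 1--22.

\bibitem{dL} K. de Leeuw, \emph{On $L_p$ multipliers}, Ann. of Math. \textbf{81} (1965), 364--379.

\bibitem{EG} L. C. Evans and R. F. Gariepy, \emph{Measure Theory and Fine Properties of Functions}, CRC Press, Boca Raton, 1992.

\bibitem{ELR} G. Ewald, D. G. Larman and C. A. Rogers, \emph{The directions of the line segments and of the $r$-dimensional balls on the boundary of a convex body in Euclidean space}, Mathematika \textbf{17} (1970), 1--20.

\bibitem{Fe} C. Fefferman, \emph{Inequalities for strongly singular convolution operators}, Acta Math. \textbf{124} (1970), 9--36.

\bibitem{GKS} R. J. Gardner, A. Koldobsky and T. Schlumprecht, \emph{An analytic solution to the Busemann--Petty problem on sections of convex bodies}, Ann. of Math. \textbf{149} (1999), 691--703.

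\bibitem{Po} A. N. Podkorytov, \emph{Fej\'er means in the two-dimensional case} (Russian), Vestnik Leningrad. Univ. (1978), no. 13, 32--39.

\bibitem{SZ} A. Seeger and S. Ziesler, \emph{Riesz means associated with convex domains in the plane}, Math. Z. \textbf{236} (2001), 643--676.

\bibitem{Tao} T. Tao, \emph{Weak-type endpoint bounds for Riesz means}, Proc. Amer. Math. Soc. \textbf{124} (1996), 2797--2805.

\end{thebibliography}

\end{document}
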